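\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^{n-1}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\dtz}{\left.\frac{d}{dt}\right|_{t=0^+}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\vol}{vol}

\title{Ellipsoids Stochastically Maximize the Number of Vertices\\ of a Random Polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K_N$ be the convex hull of $N$ independent uniform points in a convex body $K\subset\R^n$, and let $E$ be an ellipsoid of the same volume as $K$. We show that $K_N$ and $E_N$ can be coupled so that, almost surely, $E_N$ has at least as many vertices as $K_N$ and no more volume. Thus, for every $n+2\le k\le N$, ellipsoids maximize the probability of having at least $k$ vertices; we also prove that they are the only stationary points of this probability. This settles the maximization half of Sylvester's problem for the entire distribution of the number of vertices, in all dimensions. The cases available in the literature are $k=n+2$ (Blaschke, Groemer) and $n=2$, $k=N=5$ (Marckert--Rahmani). The proof follows the variational approach of Milman--Shabelman--Yehudayoff through continuous Steiner symmetrization. Its main new ingredient is a formula for the joint law of the vertex count and the volume in terms of mixed volumes of a polytope of concave functions with a simplex.
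\end{abstract}

\section{Introduction}

A convex body in $\R^n$, $n\ge2$, is a compact convex set with non-empty interior. Given a convex body $K$ and $N\ge n+1$, let $X_1,\ldots,X_N$ be independent and uniform in $K$, and set $K_N=\conv\{X_1,\ldots,X_N\}$. We write $|\cdot|$ for volume and $f_0$ for the number of vertices. The law of $f_0(K_N)$ is an affine invariant of $K$, described by the numbers
\[
p_{N,k}(K):=\Prob\big(f_0(K_N)\ge k\big),\qquad n+2\le k\le N .
\]
Sylvester's problem, which goes back to 1864 \cite{Syl}, asks for the bodies which make these probabilities extremal. Its original form concerns four points in the plane, and Blaschke \cite{Bla} showed that $p_{4,4}$ is largest for ellipses and smallest for triangles.

Groemer \cite{Gro1,Gro2} proved that for fixed $|K|$ and $q\ge1$, the moment $\E|K_N|^q$ is minimal precisely for ellipsoids. By Efron's identity \cite{Efr}, ellipsoids therefore maximize $\E f_0(K_N)$. They also maximize $p_{N,n+2}$, since
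\[
1-p_{N,n+2}(K)=\binom{N}{n+1}\,\E\big(|K_{n+1}|/|K|\big)^{N-n-1}.
\]
Paouris and Pivovarov (see \cite{PP}) upgraded the moment inequalities for the \emph{volume} to stochastic dominance. None of this determines the maximizers of $p_{N,k}$ for $k>n+2$: Buchta's identity \cite{Buc} does express $p_{N,k}$ through moments of volumes, but with alternating signs.

Beyond that range, the literature treats only the planar case with $k=N$. B\'ar\'any \cite{Bar} found the logarithmic asymptotics of $p_{N,N}(K)$ as $N\to\infty$. Marckert and Rahmani \cite{MR} extended Blaschke's theorem to $N=5$ with the help of computer algebra, and conjectured it for all $N$; the case $N\ge6$ is listed as open in \cite{MM}. In the range $n+2<k<N$, where the distribution is concentrated for large $N$, we know of no sharp result. Brunel \cite{Bru} gave bounds on the moments of $f_0(K_N)$ which are uniform in $K$ and have the right order of growth.

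\medskip

Our main result compares the two distributions in full, and does so jointly with the volume.

\begin{thm}\label{thm:main}
Let $K$ be a convex body in $\R^n$, $n\ge2$, let $E$ be an ellipsoid with $|E|=|K|$, and let $N\ge n+1$. Then $K_N$ and $E_N$ can be realized on one probability space so that almost surely
\[
f_0(K_N)\le f_0(E_N)\qquad\text{and}\qquad |K_N|\ge|E_N| .
\]
\end{thm}

Next, we show that $p_{N,k}$ has no stationary points other than its maximizers. For $x\in\R^n$ let
\[
\pi_{N,k}(x):=\Prob\big(f_0(\conv\{x,X_2,\ldots,X_N\})\ge k\big).
\]

\begin{thm}\label{thm:stationary}
Let $K$ be a convex body in $\R^n$, $n\ge2$, and let $n+2\le k\le N$. Then $\pi_{N,k}$ is constant on $\partial K$ iff $K$ is an ellipsoid.
\end{thm}

\begin{cor}\label{cor:tails}
For every convex body $K$ in $\R^n$, $n\ge 2$, every ellipsoid $E$ and all $n+2\le k\le N$,
\[
p_{N,k}(K)\le p_{N,k}(E),
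\]
with equality iff $K$ is an ellipsoid.
\end{cor}

In particular, $\E\,\varphi(f_0(K_N))\le\E\,\varphi(f_0(E_N))$ for every non-decreasing $\varphi$, and any upper tail bound for the number of vertices in a ball holds verbatim in every convex body. When $n\le3$, the number of vertices almost surely determines all face numbers, so the whole $f$-vector is dominated. The endpoint $k=N$, $n=2$ of Corollary \ref{cor:tails} is the upper bound conjectured in \cite{MR}. We do not address the corresponding minimization problem.

\begin{rem}
Convexity cannot be dropped: in a sufficiently thin spherical shell, all $N$ points are vertices with probability close to $1$. Hence, unlike its counterpart for the volume, the comparison of vertex numbers is not a special case of a rearrangement inequality for general sets.
\end{rem}

We now describe the three steps of the proof.

\subsection{The variational scheme}

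Milman, Shabelman and Yehudayoff \cite{MSY} solved the equation $I^2K=cK$ for the intersection body operator by viewing it as an Euler--Lagrange equation and testing it against the continuous Steiner symmetrization $\{S_u^tK\}$. A fiberwise formula for the functional, combined with Brunn's concavity principle, shows that the derivative at $t=0^+$ is non-negative and can vanish only if midpoints of parallel chords are coplanar. See \cite{DW,LX} for later applications of this idea to projection and centroid bodies.

We use the same scheme. The constancy of $\pi_{N,k}$ on $\partial K$ is the Euler--Lagrange equation of $p_{N,k}$, and it implies that $\dtz p_{N,k}(S_u^tK)=0$ for all $u\in\Sn$. The difficulty is to find a suitable formula. Once the projections of the $X_i$ onto $u^\perp$ are fixed, their heights range over a box, which is translated as $t$ varies. But the heights producing at least $k$ vertices form a non-convex set, to which Brunn's principle does not apply.

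\subsection{A new formula for the law of $(f_0(K_N),|K_N|)$}

We therefore fix only those points whose projections are extreme, as Marckert and Rahmani do in the plane, and integrate over \emph{all} coordinates of the remaining ones. Write points of $\R^n$ as $(y,s)\in\R^{n-1}\times\R$.

\begin{defn}[Pinned body]\label{def:pinned}
A frame is a tuple $\bb=(b_1,\ldots,b_m)$ of points which affinely span $\R^{n-1}$; set $D=\conv\bb$. A pinned body over $\bb$ is a triple $\xi=(g^-,g^+,h)$, where $g^-$ is convex and $g^+$ is concave, both are continuous on $D$, and $h\in\R^m$ satisfies $g^-(b_i)\le h_i\le g^+(b_i)$. Its underlying convex set and its pins are
\[
L=\{(y,s):y\in D,\ g^-(y)\le s\le g^+(y)\},\qquad q_i=(b_i,h_i).
\]
\end{defn}

For $x=(x_1,\ldots,x_l)\in(D\times\R)^l$, let
\begin{equation}\label{eq:W}
W(x)=|\conv\{q_1,\ldots,q_m,x_1,\ldots,x_l\}|,\qquad w_0=W(\emptyset),\qquad w=|L| ,
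\end{equation}
and for $v\in\R$ and $j\ge0$ define
\begin{equation}\label{eq:aj}
\Lambda_l(v)=|\{x\in L^l:W(x)\le v\}|,\qquad
a_j(v)=a_j(\xi,v)=\sum_{l=0}^j\frac{(-v)^{j-l}}{l!\,(j-l)!}\,\Lambda_l(v).
\end{equation}
Here $\Lambda_0=a_0=1_{[w_0,\infty)}$. It turns out that the probability of any event which is increasing in the number of vertices and decreasing in the volume is a \emph{positive} combination of the numbers $a_j(v)$ (Proposition \ref{prop:formula}). In spite of the alternating signs in (\ref{eq:aj}), these numbers are limits of mixed volumes (Proposition \ref{prop:mixed}), and so we obtain:

\begin{thm}\label{thm:concave}
Fix a frame and $j\ge1$. On the convex set $\{(\xi,v):w_0(\xi)<v<w(\xi)\}$, the function $a_j$ is positive and $a_j^{1/j}$ is concave.
\end{thm}

Monotonicity under continuous Steiner symmetrization, and with it Theorem \ref{thm:main}, then follows from Pr\'ekopa's theorem.

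\subsection{Analysis of equality}

If the derivative at $t=0^+$ vanishes, the equality case of the Brunn--Minkowski inequality shows that $a_j$, for $j=k-n-1$, does not change with $t$ over almost every simplicial frame. We then move one pin to the boundary and take $v$ small, so that $a_j(v)$ only feels the boundary near that pin. This leads to the following statement.

\begin{thm}\label{thm:midpoints}
Let $K$ be a convex body in $\R^n$, $n\ge2$, let $n+2\le k\le N$ and $u\in\Sn$. Then $\dtz p_{N,k}(S_u^tK)$ exists and is non-negative. If it vanishes, then the midpoints of the chords parallel to $u$ which meet $\interior K$ lie in a hyperplane.
\end{thm}

\subsection{Organization}

Section \ref{sec:prelim} lists the classical results we use. Section \ref{sec:formula} derives the formulas and proves Theorem \ref{thm:concave}. Section \ref{sec:Steiner} treats monotonicity and the first variation, and Section \ref{sec:equality} proves Theorem \ref{thm:midpoints}. The main results are deduced in Section \ref{sec:proofs}, and Section \ref{sec:remarks} contains further remarks.

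\section{Preliminaries and notation}\label{sec:prelim}

For non-empty compact convex sets $A,C$ in an $r$-dimensional Euclidean space, the mixed volumes are defined by
\begin{equation}\label{eq:Steiner}
\vol(A+\lambda C)=\sum_{j=0}^r\binom rj V(A[j],C[r-j])\,\lambda^{r-j},\qquad\lambda\ge0 .
\end{equation}
They are non-negative, translation invariant and monotone under inclusion. The general Brunn--Minkowski theorem, a consequence of the Alexandrov--Fenchel inequality, states that for $1\le j\le r$,
\begin{equation}\label{eq:GBM}
A\mapsto V(A[j],C[r-j])^{1/j}\ \text{ is concave under Minkowski combinations}
\end{equation}
\cite[Section 7.4]{Sch}. In the classical case $j=r$, two convex bodies of equal volume whose Minkowski average has that same volume are translates \cite[Theorem 7.1.1]{Sch}.

We also use the following four results.
\begin{enumerate}
\item Marginals of log-concave functions are log-concave (Pr\'ekopa \cite{Pre}).
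\item Every convex body admits a sequence of iterated Steiner symmetrals converging to a Euclidean ball in the Hausdorff metric \cite[Section 10.3]{Sch}.
\item If in every direction the midpoints of the chords through the interior of a convex body lie in a hyperplane, then the body is an ellipsoid (Bertrand--Brunn; see \cite{Sol}).
\item If $P_1,P_2$ are probability measures on a Polish space with a closed partial order $\preceq$, and $P_1(G)\le P_2(G)$ for all closed increasing sets $G$, then they have a coupling supported on $\{a\preceq b\}$ (Strassen; see \cite[Theorem 1]{KKO}).
\end{enumerate}

We order $\mathbb N\times\R$ by declaring $(k,r)\preceq(k',r')$ if $k\le k'$ and $r\ge r'$. The closed increasing sets are then the sets
\begin{equation}\label{eq:G}
G=\{(k,r):r\le\tau_k\},\qquad (\tau_k)\subset[-\infty,\infty]\ \text{ non-decreasing}.
\end{equation}

Finally, we record some properties of the function $W$ from (\ref{eq:W}). Here $h\in\R^m$ is arbitrary.

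\begin{lem}\label{lem:W}
$W$ is continuous in $(h,x)$. For fixed projections of $x_1,\ldots,x_l$, it is a convex function of $h$ and of the heights of the $x_i$. In particular $w_0$ is convex in $h$. If $v\ne w_0$, then $\{x\in(D\times\R)^l:W(x)=v\}$ is a null-set.
\end{lem}

\begin{proof}
Continuity is clear. The height of the top of the convex hull over a given $y\in D$ is a maximum of linear functions of the heights, and that of the bottom is a minimum. Integrating the difference over $D$ gives convexity, as in \cite{RS}. As a function of the heights of the $x_i$, the minimum of $W$ is $w_0$, and any higher level set is the boundary of a convex set. Now apply Fubini's theorem.
\end{proof}

\section{Formulas for pinned bodies}\label{sec:formula}

Throughout this section the frame is fixed. It is convenient to let $\nu$ be either Lebesgue measure on $D$ or a positive multiple of the counting measure on a finite set $Y\subset\interior D$. Let $\bar\nu$ be the product of $\nu$ with Lebesgue measure on $\R$. The quantities in (\ref{eq:W}) and (\ref{eq:aj}) are now computed with $\bar\nu$ and its powers in place of volume.

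\subsection{The joint law in terms of $a_j$}

For $x\in L^l$, let $e(x)$ be the number of indices $i$ such that $x_i$ is a vertex of the convex hull of $x$ and the pins. Define finite measures on $[w_0,w]$ by $\mu_0=\delta_{w_0}$ and
\[
\mu_i(A)=\frac1{i!}\,\bar\nu^{\,i}\{x\in L^i:e(x)=i,\ W(x)\in A\},\qquad i\ge1 .
\]

\begin{lem}\label{lem:identities}
Let $M\ge0$ and $\Phi(r)=r^M$.
\begin{enumerate}
\item For $0\le i\le M$ and Borel $A\subset\R$,
\[
\bar\nu^M\{x\in L^M:e(x)=i,\ W(x)\in A\}=\int_A\Phi^{(i)}\,d\mu_i .
\]
\item For all $j\ge0$,
\begin{equation}\label{eq:aj-mu}
a_j(v)=\sum_{i=0}^j\int_{(-\infty,v]}\frac{(r-v)^{j-i}}{(j-i)!}\,d\mu_i(r).
\end{equation}
Consequently, with $a_{-1}:=0$,
\begin{equation}\label{eq:recursion}
\mu_j((-\infty,v])=a_j(v)+\int_{-\infty}^v a_{j-1}(r)\,dr .
\end{equation}
\item We have $a_j(v)=0$ for $v<w_0$. If $j\ge1$ then $a_j(w)=0$, and if in addition $\nu$ is Lebesgue measure then $a_j(w_0)=0$.
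\end{enumerate}
\end{lem}

\begin{proof}
(1) Outside a null-set, the points are distinct from each other and from the pins. Then $x_1,\ldots,x_i$ are precisely the vertices among them iff $e(x_1,\ldots,x_i)=i$ and the other $M-i$ points lie in the convex hull of $x_1,\ldots,x_i$ and the pins. That hull is contained in $L$ and has measure $W(x_1,\ldots,x_i)=W(x)$. There are $\binom Mi$ choices for the indices of the vertices, and $\binom Mi\, i!\,r^{M-i}=\Phi^{(i)}(r)$.

(2) By the first part, $\Lambda_l(v)/l!=\sum_{i\le l}\int_{(-\infty,v]}\frac{r^{l-i}}{(l-i)!}\,d\mu_i(r)$. Substituting this into (\ref{eq:aj}) and using the binomial theorem gives (\ref{eq:aj-mu}). Integrating (\ref{eq:aj-mu}) for $j-1$ with respect to $v$ gives (\ref{eq:recursion}).

(3) Use (\ref{eq:aj}), noting that $\Lambda_l(v)=0$ for $v<w_0$, that $\Lambda_l(w)=w^l$, and that $\Lambda_l(w_0)=w_0^l$ in the Lebesgue case.
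\end{proof}

\begin{prop}\label{prop:formula}
Let $M\ge0$, $\Phi(r)=r^M$ and $-\infty<\sigma_0\le\sigma_1\le\cdots\le\sigma_M\le w$. Then
\begin{equation}\label{eq:formula}
\bar\nu^M\{x\in L^M:W(x)\le\sigma_{e(x)}\}
=\sum_{i=0}^M\Phi^{(i)}(\sigma_i)\,a_i(\sigma_i)+\sum_{i=1}^M\int_{\sigma_{i-1}}^{\sigma_i}\Phi^{(i)}(v)\,a_{i-1}(v)\,dv .
\end{equation}
In particular, for $0\le j\le M-1$,
\begin{equation}\label{eq:tail}
\bar\nu^M\{x\in L^M:e(x)\ge j+1\}=\frac{M!}{(M-j-1)!}\int_0^w v^{M-j-1}a_j(v)\,dv .
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem:identities}, the left-hand side of (\ref{eq:formula}) equals $\sum_i\int_{(-\infty,\sigma_i]}\Phi^{(i)}d\mu_i$, and $d\mu_i=da_i+a_{i-1}\,dv$. Integration by parts shows that the $i$-th term is
\[
\Phi^{(i)}(\sigma_i)a_i(\sigma_i)-\int_{-\infty}^{\sigma_i}\Phi^{(i+1)}a_i\,dv+\int_{-\infty}^{\sigma_i}\Phi^{(i)}a_{i-1}\,dv .
\]
Summing over $i$, and using $a_{-1}=0$ and $\Phi^{(M+1)}=0$, we get (\ref{eq:formula}). For (\ref{eq:tail}), take $\sigma_i=-1$ for $i\le j$ and $\sigma_i=w$ for $i>j$, and recall that $a_i(w)=0$ for $i\ge1$.
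\end{proof}

Since $a_j$ vanishes on $(-\infty,0)$, all the coefficients which matter in (\ref{eq:formula}) are non-negative.

\subsection{The $a_j$ as mixed volumes}

In this subsection $\nu$ is the counting measure on $Y$. Let $\mathcal I=Y\times\{+,-\}$ and $d=|\mathcal I|$. For $z\in\R^{\mathcal I}$, write $\Sigma z$ for the sum of the coordinates; inequalities between vectors are understood coordinatewise.

Given $S\subset\mathcal I$ and $z\in\R^S$, we define its envelope $\hat z\in\R^{\mathcal I}$ as follows. For each sign $\epsilon$, take the least concave function on $D$ which is at least $\epsilon h_i$ at every $b_i$, and at least $z_{(y,\epsilon)}$ at $y$ whenever $(y,\epsilon)\in S$. Let $\hat z_{(y,\epsilon)}$ be its value at $y$. On $\R^{\mathcal I}$, the map $z\mapsto\hat z$ is monotone and idempotent, and $\hat z\ge z$. Each coordinate of $\hat z$ is a maximum of finitely many linear functions of $(z,h)$.

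Define $\gamma\in\R^{\mathcal I}$ by $\gamma_{(y,\epsilon)}=\epsilon g^\epsilon(y)$. Then $\hat\gamma=\gamma$ and $\Sigma\gamma=w$. The envelope $z^0$ of the pins alone (the case $S=\emptyset$) satisfies $\Sigma z^0=w_0$, and $z^0\le\hat z$ for all $z$. Set
\[
Z(\xi)=\{z\in\R^{\mathcal I}:\hat z\le z\le\gamma\},\qquad Z(\xi,v)=\{z\in Z(\xi):\Sigma z=v\}.
\]
Then $Z(\xi)$ is a compact convex polytope containing $z^0$ and $\gamma$, so $Z(\xi,v)$ is non-empty for $w_0\le v\le w$. The defining conditions are jointly convex in $(z,\xi,v)$, and hence for $\theta\in[0,1]$,
\begin{equation}\label{eq:inclusion}
Z\big((1-\theta)\xi+\theta\xi',\,(1-\theta)v+\theta v'\big)\supseteq(1-\theta)Z(\xi,v)+\theta Z(\xi',v').
\end{equation}

Let $T$ be the simplex $\{z\in\R^{\mathcal I}:z\le0,\ \Sigma z=-1\}$. We identify the parallel hyperplanes $\{\Sigma z=\text{const}\}$ by translation, and normalize volume on them so that deleting any one coordinate is volume preserving.

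\begin{prop}\label{prop:mixed}
For $w_0\le v\le w$ and $0\le j\le d-1$,
\[
a_j(\xi,v)=\frac{(d-1)!}{j!}\,V\big(Z(\xi,v)[j],\,T[d-1-j]\big).
\]
\end{prop}

\begin{proof}
Let $\lambda>v-w_0$. We first claim that
\begin{equation}\label{eq:sum}
Z(\xi,v)+\lambda T=\{z\le\gamma:\ \Sigma z=v-\lambda,\ \Sigma\hat z\le v\}.
\end{equation}
A point $z$ of the left-hand side satisfies $z\le p$ for some $p\in Z(\xi,v)$, so $\hat z\le\hat p=p\le\gamma$, and $z$ belongs to the right-hand side. Conversely, if $z$ belongs to the right-hand side, then $\hat z\in Z(\xi)$ and $\Sigma\hat z\le v\le\Sigma\gamma$. The segment $[\hat z,\gamma]$ therefore contains a point $p\in Z(\xi,v)$. As $p\ge\hat z\ge z$, we have $z-p\in\lambda T$.

To compute the volume of (\ref{eq:sum}), call $z\in\R^S$ \emph{tight} if $z_\alpha=\hat z_\alpha\le\gamma_\alpha$ for all $\alpha\in S$. Split the set (\ref{eq:sum}) according to the contact set $S=\{\alpha:z_\alpha=\hat z_\alpha\}$. This is a proper subset of $\mathcal I$, because $\Sigma z<w_0\le\Sigma\hat z$. Points lying strictly below an envelope do not affect it, so the restriction $z_S$ is tight and has the same envelope as $z$. Thus the piece with contact set $S$ is parametrized by
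\begin{itemize}
\item a tight vector $z_S$ with $r:=\Sigma\widehat{z_S}\le v$, and
\item the gaps $\hat z_\alpha-z_\alpha$ for $\alpha\notin S$, which are arbitrary positive numbers with sum $\lambda+r-v>0$.
\end{itemize}
By Fubini's theorem, the volume of this piece is
\[
\int_{\{z_S\text{ tight},\ r\le v\}}\frac{(\lambda+r-v)^{d-1-|S|}}{(d-1-|S|)!}\,dz_S .
\]

To a tight $z_S$ attach the points $(y,\epsilon z_{(y,\epsilon)})$, $(y,\epsilon)\in S$, of $L$. Those with sign $+$ lie on or above the top of the convex hull of the pins, and those with sign $-$ lie on or below its bottom. Hence the points of one sign have no influence on the opposite side of the hull. It follows that tight vectors describe the configurations over $Y$ in which every point lies on the top or on the bottom of the convex hull of the configuration and the pins, and that $r$ is the value of $W$ on the configuration. Given all the other points, there are at most two heights at which a point lies on the top or bottom without being a vertex. Similarly, it lies on both for at most one height. So, up to null-sets, the tight vectors with $|S|=i$ correspond bijectively to the unordered configurations $x$ of $i$ points with $e(x)=i$, and $\sum_{|S|=i}dz_S$ is pushed forward by $r$ to $\mu_i$. Using the binomial theorem and (\ref{eq:aj-mu}), we get
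\[
\vol\big(Z(\xi,v)+\lambda T\big)
=\sum_{i=0}^{d-1}\int_{(-\infty,v]}\frac{(\lambda+r-v)^{d-1-i}}{(d-1-i)!}\,d\mu_i(r)
=\sum_{j=0}^{d-1}a_j(v)\,\frac{\lambda^{d-1-j}}{(d-1-j)!}.
\]
This holds for all large $\lambda$, so we may compare coefficients with (\ref{eq:Steiner}).
\end{proof}

\subsection{Concavity}

\begin{proof}[Proof of Theorem \ref{thm:concave}]
The set in the statement is convex, since $w_0$ is convex in $\xi$ and $w$ is linear. We indicate the dependence on $\nu$ by a superscript, omitting it for Lebesgue measure.

Suppose first that $\nu$ is a counting measure with $d>j$. By Proposition \ref{prop:mixed}, (\ref{eq:inclusion}), (\ref{eq:GBM}) and the monotonicity of mixed volumes, $a_j^\nu\ge0$ and $(a_j^\nu)^{1/j}$ is concave on $\{w_0^\nu\le v\le w^\nu\}$. The same is true for multiples of $\nu$, as $a_j^{\kappa\nu}(\kappa v)=\kappa^ja_j^\nu(v)$.

Now let $\nu_\delta$ be $\delta^{n-1}$ times the counting measure on $\delta\mathbb Z^{n-1}\cap\interior D$, and fix $(\xi,v)$ with $w_0<v<w$. The vertical chord lengths of the hulls in (\ref{eq:W}) with $x\in L^l$ are uniformly bounded non-negative concave functions on $D$. They are thus equi-Lipschitz on compact subsets of $\interior D$, and $W^{\nu_\delta}\to W$ uniformly on $L^l$ as $\delta\to0$. Moreover, the restriction of $\bar\nu_\delta$ to $L$ converges weakly to Lebesgue measure on $L$. Since $W$ is continuous and $\{W=v\}$ is null by Lemma \ref{lem:W}, we obtain $\Lambda_l^{\nu_\delta}(v)\to\Lambda_l(v)$ for every $l$. Therefore $a_j^{\nu_\delta}(\xi,v)\to a_j(\xi,v)$. As $w_0^{\nu_\delta}<v<w^{\nu_\delta}$ for small $\delta$, non-negativity and the concavity inequality pass to the limit.

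It remains to prove positivity. A non-negative concave function on $(w_0,w)$ is either positive or identically zero. By (\ref{eq:recursion}) and $a_{j+1}(w)=0$, we have $\int_{w_0}^wa_j\,dv=\mu_{j+1}(\R)$, so it suffices to show that $\mu_{j+1}\ne0$. Let $Q$ be the convex hull of the pins. As $w_0<w$, there is a ball $B\subset\interior L$ which is strictly separated from $Q$ by a hyperplane, with unit normal $\theta$ pointing towards $B$. Points of $\partial B$ whose outer normal is close to $\theta$ are exposed points of $\conv(Q\cup B)$. Any $j+1$ distinct such points satisfy $e=j+1$, and so do all small perturbations of them.
\end{proof}

From now on, $\nu$ is Lebesgue measure.

\section{Continuous Steiner symmetrization}\label{sec:Steiner}

Fix $u\in\Sn$ and choose coordinates in which $u$ is vertical. Let $P\subset\R^{n-1}$ be the projection of $K$, and write
\[
K=\{(y,s):y\in P,\ |s-c(y)|\le\ell(y)\}.
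\]
The functions $\ell+c$ and $\ell-c$ are concave, so $c$ and $\ell$ are locally Lipschitz on $\interior P$, where also $\ell>0$. For $t\in[0,2]$ let
\[
g_t^\pm=(1-t)c\pm\ell,\qquad K^t=S_u^tK=\{(y,s):y\in P,\ g_t^-(y)\le s\le g_t^+(y)\}.
\]
These are convex bodies of volume $|K|$. We have $K^0=K$, the body $K^1$ is the Steiner symmetral of $K$, and $K^{2-t}$ is the reflection of $K^t$ in $u^\perp$.

\subsection{Monotonicity}

\begin{prop}\label{prop:monotone}
For every $G$ as in (\ref{eq:G}), the function $t\mapsto\Prob\big((f_0(K^t_N),|K^t_N|)\in G\big)$ is non-decreasing on $[0,1]$.
\end{prop}

\begin{proof}
Let $\mathcal B_m$ be the set of $m$-tuples in $\interior P$ which form the vertex set of an $(n-1)$-dimensional polytope. For $\bb\in\mathcal B_m$, let $H_t=\prod_i[g_t^-(b_i),g_t^+(b_i)]$. For $h\in H_t$, let $\xi_{t,h}=(g_t^-,g_t^+,h)$, a pinned body over $\bb$ with underlying set $L_t$. Its volume $w=2\int_D\ell$ does not depend on $t$ or $h$.

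Almost surely, the projections of the $N$ points are distinct and their convex hull has $m\in\{n,\ldots,N\}$ vertices, all in $\interior P$. The $m$ points over these vertices are themselves vertices of $K_N^t$. We regard them as pins; the other points then lie in $L_t$. Hence
\begin{equation}\label{eq:decomposition}
|K|^N\,\Prob\big((f_0(K^t_N),|K^t_N|)\in G\big)=\sum_{m=n}^N\binom Nm\int_{\mathcal B_m}F_\bb(t)\,d\bb,
\end{equation}
where
\[
F_\bb(t)=\int_{H_t}\big|\{x\in L_t^{N-m}:W(x)\le\tau_{m+e(x)}\}\big|\,dh .
\]
We show that each $F_\bb$ is non-decreasing on $[0,1]$. Apply (\ref{eq:formula}) with $M=N-m$ and $\sigma_i=\max(-1,\min(\tau_{m+i},w))$. It expresses $F_\bb$ as a mixture, with non-negative weights independent of $t$, of the functions
\[
\mathcal A_{j,v}(t)=\int_{H_t}a_j(\xi_{t,h},v)\,dh,\qquad j\ge0,\quad 0\le v\le w .
\]
The integrand, extended by zero for $h\notin H_t$, is log-concave in $(t,h)\in[0,2]\times\R^m$. Indeed, $\xi_{t,h}$ is affine in $(t,h)$. For $j=0$ the integrand is the indicator of a convex set. For $j\ge1$ it vanishes unless $w_0<v<w$, by Lemma \ref{lem:identities}, and there Theorem \ref{thm:concave} applies.

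By Pr\'ekopa's theorem, $\mathcal A_{j,v}$ is log-concave on $[0,2]$. Reflection in $u^\perp$ gives $\mathcal A_{j,v}(2-t)=\mathcal A_{j,v}(t)$. Hence $\mathcal A_{j,v}$ is non-decreasing on $[0,1]$.
\end{proof}

\subsection{The first variation}

\begin{lem}\label{lem:variation}
Let $D\subset\R^{n-1}$ be compact, let $g^-\le g^+$ and $\beta$ be bounded Borel functions on $D$, and let $A_t=\{(y,s):y\in D,\ g^-(y)\le s+t\beta(y)\le g^+(y)\}$. Let $\chi$ be a bounded symmetric Borel function on $(D\times\R)^l$, $l\ge1$, and set $\Pi(x)=\int_{A_0^{l-1}}\chi(x,\cdot)$. If for a.e.\ $y\in D$ the function $\Pi(y,\cdot)$ is continuous at $g^-(y)$ and at $g^+(y)$, then
\[
\dtz\int_{A_t^l}\chi=l\int_D\beta(y)\big[\Pi(y,g^-(y))-\Pi(y,g^+(y))\big]\,dy .
\]
\end{lem}

\begin{proof}
We have $|A_t\triangle A_0|=O(t)$. Writing $1_{A_t}=1_{A_0}+(1_{A_t}-1_{A_0})$ in each variable, we get
\[
\int_{A_t^l}\chi-\int_{A_0^l}\chi
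=l\int_D\Big(\int_{g^+(y)}^{g^+(y)-t\beta(y)}-\int_{g^-(y)}^{g^-(y)-t\beta(y)}\Big)\Pi(y,s)\,ds\,dy+O(t^2).
\]
Divide by $t$ and use dominated convergence.
\end{proof}

\begin{cor}\label{cor:EL}
For $n+2\le k\le N$,
\[
\dtz p_{N,k}(K^t)=\frac N{|K|}\int_Pc(y)\big[\pi_{N,k}(y,g_0^-(y))-\pi_{N,k}(y,g_0^+(y))\big]\,dy .
\]
In particular, if $\pi_{N,k}$ is constant on $\partial K$, then this derivative vanishes for every $u\in\Sn$.
\end{cor}

\begin{proof}
The indicator $\chi$ of the event that $N$ points have a convex hull with at least $k$ vertices is locally constant at tuples in general position. For each fixed first point, almost every tuple is in general position. So $\pi_{N,k}$ is continuous by dominated convergence, and Lemma \ref{lem:variation} applies with $D=P$ and $\beta=c$.
\end{proof}

\section{Characterization of equality}\label{sec:equality}

In this section we prove Theorem \ref{thm:midpoints}. The derivative exists by Corollary \ref{cor:EL} and is non-negative by Proposition \ref{prop:monotone}. Assume from now on that it vanishes. We must show that $c$ is affine on $\interior P$. Set
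\[
M=N-n,\qquad j=k-n-1,\qquad\text{so that }\ 1\le j\le M-1 .
\]

\subsection{Simplicial frames}

We use only the frames $\bb\in\mathcal B_n$. For these $D$ is a simplex, and $w_0=0$ for every $h$. Let $\bar c$ be the affine function which agrees with $c$ at $b_1,\ldots,b_n$, and put
\[
\tilde c=c-\bar c,\qquad H=\prod_{i=1}^n[-\ell(b_i),\ell(b_i)],\qquad
A(t,h,v)=a_j\big(((1-t)\tilde c-\ell,\,(1-t)\tilde c+\ell,\,h),\,v\big).
\]

\begin{lem}\label{lem:constant}
For a.e.\ $\bb\in\mathcal B_n$ the following holds: for all $h\in H$ and $v\in(0,w)$, the value $A(t,h,v)$ does not depend on $t\in[0,2]$.
\end{lem}

\begin{proof}
Consider (\ref{eq:decomposition}) for the event $\{f_0\ge k\}$. All the $F_\bb$ are non-decreasing on $[0,1]$. By Fatou's lemma, for a.e.\ $\bb\in\mathcal B_n$,
\begin{equation}\label{eq:Fatou}
\liminf_{t\to0^+}\frac{F_\bb(t)-F_\bb(0)}t=0 .
\end{equation}
Fix such a $\bb$. The shear $(y,s)\mapsto(y,s-(1-t)\bar c(y))$ preserves volumes and convex hulls, so by (\ref{eq:tail}),
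\[
F_\bb(t)=\frac{M!}{(M-j-1)!}\int_H\int_0^wv^{M-j-1}A(t,h,v)\,dv\,dh .
\]
The function $\Theta=(v^{M-j-1}A)^{1/(M-1)}$ is a weighted geometric mean of $v$ and $A^{1/j}$. By Theorem \ref{thm:concave}, it is positive and concave on $[0,2]\times H\times(0,w)$. Hence the sets
\[
C_t=\{(h,v,\zeta)\in H\times(0,w)\times\R^{M-1}:|\zeta|\le\Theta(t,h,v)\}\subset\R^N
\]
are bounded and convex, have non-empty interior, and satisfy $C_{(1-\theta)t+\theta t'}\supseteq(1-\theta)C_t+\theta C_{t'}$. Moreover, $F_\bb(t)$ is a constant multiple of $|C_t|$.

By the Brunn--Minkowski inequality, $F_\bb^{1/N}$ is concave on $[0,2]$. It is also positive and symmetric about $t=1$, so (\ref{eq:Fatou}) forces it to be constant. Thus $|C_0|=|C_{t/2}|=|C_t|$ for every $t$, and by the equality case, the closures of $C_0$ and $C_t$ are translates. They have the same projection onto the $(h,v)$ coordinates and are both symmetric in $\zeta$, so they coincide. This proves the claim for $h\in\interior H$. It extends to all of $H$, since $A(t,\cdot,v)$ is continuous for $v>0$ by (\ref{eq:aj}), Lemma \ref{lem:W} and dominated convergence.
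\end{proof}

\subsection{Moving a pin to the boundary}

\begin{proof}[Proof of Theorem \ref{thm:midpoints}]
Suppose that $c$ is not affine on $\interior P$. Almost every $b_1\in\interior P$ is a point of differentiability of $c$. For any such point, the continuous function
\[
R(y)=c(y)-c(b_1)-\langle\nabla c(b_1),y-b_1\rangle
\]
is not identically zero, so it has a strict constant sign on some non-empty open set. By Fubini's theorem, we can therefore choose $\bb\in\mathcal B_n$ satisfying the conclusion of Lemma \ref{lem:constant}, such that $c$ is differentiable at $b_1$ and $R(b_2),\ldots,R(b_n)$ are all non-zero and of the same sign. A point of $D$ has the form $y=b_1+\sum_{i\ge2}\lambda_i(b_i-b_1)$ with $\lambda_i\ge0$, and as $y\to b_1$,
\[
\tilde c(y)=-\sum_{i\ge2}\lambda_iR(b_i)+o(|y-b_1|).
\]
So there is a neighborhood $U$ of $b_1$ in $D$ such that $\tilde c$ has a strict constant sign on $U\setminus\{b_1\}$.

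Let $g^\pm=\tilde c\pm\ell$, take $h=(\ell(b_1),0,\ldots,0)\in H$, and let $\bar h$ be the affine function with $\bar h(b_i)=h_i$. For a single point of $D\times\R$ we have
\[
W(y,s)=\frac{|D|}n\,|s-\bar h(y)| .
\]
The concave function $\bar h-g^-$ is positive at all vertices of $D$, hence on $D$. The concave function $g^+-\bar h$ vanishes at $b_1$ and is positive at the other vertices, hence on $D\setminus\{b_1\}$. By compactness, for all small $v\in(0,w)$,
\[
W(y,g^-(y))>v\ \text{ on }D,\qquad\{y\in D:W(y,g^+(y))\le v\}\subset U .
\]
Fix such a $v$ for which, in addition, $\{y:W(y,g^+(y))=v\}$ is null; this excludes only countably many values.

For $x\in D\times\R$, denote by $\Lambda_l^x$ and $a_l^x$ the quantities (\ref{eq:aj}) for the set $L$ bounded by $g^\pm$, with $x$ added to the pins. By Lemma \ref{lem:W}, $\Lambda_l^x(v)$ is continuous in the height of $x$ wherever $W(x)\ne v$. We may thus apply Lemma \ref{lem:variation} with $\beta=\tilde c$ and $\chi=1_{\{W\le v\}}$ to each term of (\ref{eq:aj}) with $l\ge1$; the term $l=0$ does not depend on $t$. Summing, we obtain
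\[
\dtz A(t,h,v)=\int_D\tilde c(y)\Big[a_{j-1}^{(y,g^-(y))}(v)-a_{j-1}^{(y,g^+(y))}(v)\Big]\,dy .
\]
For $x\in L$, we have $a^x_{j-1}(v)=0$ if $W(x)>v$. If $W(x)<v$, then $a^x_{j-1}(v)>0$: for $j=1$ it equals $1$, and for $j\ge2$ this is Theorem \ref{thm:concave} applied to the enlarged frame. Consequently,
\[
\dtz A(t,h,v)=-\int_{\{y\in D\,:\,W(y,g^+(y))<v\}}\tilde c(y)\,a_{j-1}^{(y,g^+(y))}(v)\,dy .
\]
The domain of integration is a neighborhood of $b_1$ in $D$ contained in $U$, and off $b_1$ the integrand has a strict constant sign there. So the derivative is non-zero, contradicting Lemma \ref{lem:constant}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The law of $(f_0(K_N),|K_N|)$ is invariant under volume-preserving affine maps of $K$, so we may assume that $E$ is the ball to which a sequence of iterated Steiner symmetrals of $K$ converges. The uniform measures on these symmetrals converge in total variation to the uniform measure on $E$. Applying Proposition \ref{prop:monotone} at each step and passing to the limit, we get
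\[
\Prob\big((f_0(K_N),|K_N|)\in G\big)\le\Prob\big((f_0(E_N),|E_N|)\in G\big)
\]
for every closed increasing set $G$. Strassen's theorem gives a coupling of the two pairs with $(f_0(K_N),|K_N|)\preceq(f_0(E_N),|E_N|)$. To couple the polytopes, sample each from its conditional law given the corresponding pair.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stationary}]
If $K$ is an ellipsoid, its affine automorphisms preserve $\pi_{N,k}$ and act transitively on $\partial K$. Conversely, suppose that $\pi_{N,k}$ is constant on $\partial K$. By Corollary \ref{cor:EL}, $\dtz p_{N,k}(S_u^tK)=0$ for every $u\in\Sn$. By Theorem \ref{thm:midpoints} and the Bertrand--Brunn theorem, $K$ is an ellipsoid.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tails}]
The inequality, and the equality for ellipsoids, follow from Theorem \ref{thm:main} and affine invariance. If equality holds for $K$, then for all $u\in\Sn$ and $t\in[0,1]$,
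\[
p_{N,k}(K)\le p_{N,k}(S_u^tK)\le p_{N,k}(E)=p_{N,k}(K).
\]
So the derivative at $t=0^+$ vanishes for every $u$, and $K$ is an ellipsoid as in the previous proof.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\subsection{Further consequences}

\begin{enumerate}
\item Theorem \ref{thm:main} remains true when $N$ is random and independent of the points, and in particular for Poisson polytopes. Indeed, one may use the same $N$ in both bodies, and for $N\le n$ both hulls almost surely have $N$ vertices and zero volume.

\item Theorem \ref{thm:concave} also gives a sharp \emph{lower} bound for random convex chains. Let $n=2$, $D=[0,1]$, $g^-=0$ and $h=0$, and let $g^+\ge0$ be concave and continuous with $\int_Dg^+=1$. If $g^+$ is piecewise linear, it is a convex combination of the top functions of triangles of area $1$ with base $D$ and apex over $D$. These triangles differ by shears fixing the pins, so they all have the same $a_j(v)$. By concavity, $a_j(v)$ for $g^+$ is at least this common value, and by approximation the same holds for every $g^+$. By (\ref{eq:formula}), the pair $(e,W)$ for $M$ uniform points in $L$ dominates, with respect to $\preceq$, the pair for a triangle. In particular, $M$ uniform points are in convex position together with the endpoints of the base with probability at least $2^M/(M!\,(M+1)!)$, which is the value for a triangle \cite{BRSZ}. For bodies lying over their base, this is the lower bound conjectured by Marckert and Morin \cite{MM}.
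\end{enumerate}

\subsection{Limitations of the method}

Our argument uses the symmetry $t\mapsto2-t$ separately for each frame. Along a general parallel chord movement, the functions $\mathcal A_{j,v}$ are still log-concave, but their maxima may occur at different times, and integration over the frames loses this information. For this reason, the method does not identify the minimizers of $p_{N,k}$. It also says nothing about the numbers of faces of positive dimension when $n\ge4$.

\end{document}
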